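\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bin}{\{0,1\}}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbf E}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\dpExt}{\mathsf{dpExt}}
\newcommand{\tnm}{\mathsf{2nmExt}}
\newcommand{\CB}{\mathsf{CB}}
\newcommand{\Sel}{\mathsf{Sel}}
\newcommand{\BAD}{\mathrm{BAD}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\MI}{\mathrm I}

\title{Two-Source Non-Malleable Extractors with Nearly Optimal Error\\ for Every Polynomial Entropy}
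\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random function extracts from two independent $n$-bit sources of min-entropy $k\gg\log n$ with error $2^{-\Omega(k)}$, and it does so even under tampering. Explicit constructions with this error are known only for $k=\Omega(n)$ (Li, 2026). Doron and Goodman (2026) obtain error $2^{-\Omega(n^c)}$ at entropy $O(n^{1-c})$ for some constant $c>0$. At lower entropy the published constructions, including the non-malleable extractors of Li and Zhong (2024), have error $n^{-O(1)}$.

For every constant $\eta>0$ and every $k\ge n^\eta$, we construct an explicit two-source non-malleable extractor with output length $\Omega(k)$ and error $2^{-k/n^\eta}$. At every polynomial entropy $k=n^\delta$ the error is therefore $2^{-k^{1-\eta'}}$, with $\eta'>0$ as small as desired. The result is new for standard two-source extractors as well. The proof has two main parts:
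\begin{itemize}
\item a direct product theorem, in which $u$ short independent seeds of a non-malleable extractor give error exponentially small in $u$;
\item a tree of rare events that selects a seed from the two sources, and is analyzed by sieve methods.
\end{itemize}
\end{abstract}

\tableofcontents

\section{Introduction}

A randomness extractor turns a defective source of randomness into nearly uniform bits. The defect is measured by min-entropy: $X\in\bin^n$ is an $(n,k)$-source if no value has probability above $2^{-k}$. Nothing can be extracted deterministically from one such source, and Chor and Goldreich~\cite{CG88} proposed using two independent ones. Cheraghchi and Guruswami~\cite{CG14} strengthened this notion to withstand an adversary who alters the sources.

\begin{definition}
A function $\tnm:(\bin^n)^2\to\bin^m$ is a \emph{$(k,\eps)$ two-source non-malleable extractor} if the following holds. For all independent $(n,k)$-sources $X,Y$ and all $f,g:\bin^n\to\bin^n$, at least one of which has no fixed point,
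\[
\big(\tnm(X,Y),\ \tnm(f(X),g(Y))\big)\approx_\eps\big(U_m,\ \tnm(f(X),g(Y))\big).
\]
It is \emph{strong in $X$} if this remains true with $X$ appended to both sides.
\end{definition}

Here $U_m$ is uniform and independent of the other entries, and $\approx_\eps$ denotes statistical distance at most $\eps$. A family of functions is \emph{explicit} if it is computable in deterministic polynomial time. Dropping the tampered output gives a standard two-source extractor.

The probabilistic method gives such extractors with $k=O(\log(n/\eps))$~\cite{CG14}. For $k<n$ the error cannot be below $2^{-2k}$. Otherwise the first output bit would be exactly balanced on every $2^k\times2^k$ rectangle, and this forces it to be constant.

Explicit constructions have optimized the entropy and the error separately. For small entropy, Chattopadhyay and Zuckerman~\cite{CZ19} reached $k=\polylog(n)$ with error $n^{-\Omega(1)}$, and Li~\cite{Li23} reached $k=O(\log n)$ with constant error. Li and Zhong~\cite{LZ24} made both constructions non-malleable, and observed that the error cannot improve unless that of standard extractors does. These constructions end with a resilient function, which a single adversarial input can bias by an inverse polynomial~\cite{KKL88}. Cryptographic uses need much smaller error.

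For small error, the entropy rate stayed near $1/2$ for a long time~\cite{CG88,Bou05,Raz05}. Two recent papers, both based on approximate duality, went much further. Li~\cite{Li26} obtained error $2^{-\Omega(n)}$, with non-malleability, at every constant entropy rate. Doron and Goodman~\cite{DG26} obtained standard extractors for entropy $O(n^{1-c})$ with error $2^{-\Omega(n^c)}$, for some constant $c>0$.

\subsection{Our Results}

We treat every polynomial entropy, with an error exponent within a factor $O(n^\eta)$ of the best possible.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that the following holds for every constant $\eta>0$ and all sufficiently large $n$. For every integer $k$ with $n^\eta\le k\le n$, there is an explicit $(k,\eps)$ two-source non-malleable extractor, strong in $X$, with output length at least $ck$ and
\[
\eps=2^{-k/n^{\eta}}.
\]
\end{theorem}

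Equivalently, entropy $n^\eta\log(1/\eps)$ suffices for error $\eps\le1/2$. Applying the theorem with $\delta\eta$ in place of $\eta$ gives the following.

\begin{corollary}
For all constants $\delta,\eta\in(0,1)$ and all $k\ge n^\delta$, there are explicit two-source extractors and two-source non-malleable extractors for entropy $k$ with output length $\Omega(k)$ and error $2^{-k^{1-\eta}}$.
\end{corollary}

\begin{center}
\begin{tabular}{|c||c|c|c|c|}
\hline
Construction & Entropy $k$ & Output & Error & Non-malleable\\ \hline
\cite{LZ24} & $\polylog(n)$ & $\Omega(k)$ & $n^{-\Omega(1)}$ & yes\\ \hline
\cite{Li26} & $\delta n$ & $\Omega(k)$ & $2^{-\Omega_\delta(n)}$ & yes\\ \hline
\cite{Li26} & $O(n/\log n)$ & $\Omega(k)$ & $2^{-n^{1/2-\eta}}$ & yes\\ \hline
\cite{DG26} & $O(n^{1-c})$, some $c>0$ & $2k-o(k)$ & $2^{-\Omega(n^c)}$ & no\\ \hline
Theorem~\ref{thm:main} & $n^\delta$, every $\delta>0$ & $\Omega(k)$ & $2^{-k^{1-\eta}}$ & yes\\ \hline
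\end{tabular}
\end{center}

The theorem does not reach the probabilistic bound. It loses the factor $n^\eta$, so it says nothing about polylogarithmic entropy, and at constant rate the error of~\cite{Li26} is smaller. The exponent of the running time depends on $\eta$.

\subsection{Technical Overview}

We write $q=n^\gamma$ for a tiny constant $\gamma$, and treat $q^{O(1)}$ as a small overhead.

\subsubsection{Selecting a seed cheaply}

Suppose a function $\sigma=\Sel(x,y)$ has high min-entropy rate. We would like to extract a long seed $s$ from $x$ using $\sigma$, and then extract from $y$ using $s$. This can fail, because $\sigma$ may be correlated with the final output.

It does work if $\Sel$ is \emph{cheap}. By this we mean that each indicator $\one[\Sel(x,\cdot)=a]$ is very close to a short signed sum of functions of $y$, all taken from a small family that does not depend on $x$. Most long seeds are good for every member of the family at once, so the dependence becomes harmless. The same argument handles the tampered value of $\sigma$. To get error $2^{-r}$, we build a selector whose family has size $2^{rq^{O(1)}}$.

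\subsubsection{A tree of rare events}

Let each of many players fire with small probability $p$, using randomness extracted from $y$ with a seed taken from $x$. Select the first player who fires. If few players fire, truncated inclusion--exclusion shows that the selector is cheap. However, the adversary can spoil the seeds of about $n$ players and make them fire in a complicated pattern.

We therefore let a player fire only when none of its own children fires, and we repeat this for $1/\gamma$ levels. Each child receives two strings from its parent.
\begin{itemize}
\item A short \emph{tag} supplies randomness to the child's subtree. As long as the parent holds a little entropy, almost all tags are good. Some child then fires, so the parent fires rarely.
\item A \emph{label}, shorter by a factor $q$, is the string from which the child produces tags for its own children. Any $q$ labels determine the parent's label.
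\end{itemize}
The only children not known to fire rarely are those with low-entropy labels. Either there are fewer than $q$ of these, or $q$ of them determine the parent. In both cases their joint behavior has a short description. We keep their contribution exact and apply inclusion--exclusion to the others.

Inclusion--exclusion has to be adaptive, since a child may lose its entropy once others are known. We use the iterated Buchstab identity from sieve theory, and we measure entropy pointwise by Kolmogorov complexity.

\subsubsection{Error exponentially small in the number of seeds}

We need $s$ nodes to fire together with probability about $p^s$, using only $sq^{O(1)}$ bits of entropy. The standard correlation breakers have cost at least quadratic in $s$ here. We prove a direct product theorem instead. Given $u$ independent short seeds and $u\cdot\polylog(n)$ arbitrary tampered seeds, a parity that involves the output on each independent seed has bias at most $2^{-qu}$.

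The construction makes one string depend freshly on $y$ given all rows with smaller advice. It makes a second string depend freshly on the seed given all rows with larger advice. It then multiplies the two. We need freshness only for most rows, and this keeps the cost linear in $u$.

The theorem controls typical tuples of tags and not all of them. A second-moment argument in the style of the large sieve uses only typical tuples, and still gives the bound $p^s$ up to a factor $O(\log n)^s$.

\paragraph{Sources of the ideas.}
Sampling the rows of a non-malleable extractor with a second source is the framework of~\cite{CZ19}. Its connection with small error was studied in~\cite{BCDLT18}. Selection by elimination goes back to~\cite{AL93,RZ01}, trees of shrinking blocks to~\cite{BRSW12}, and sandwiching polynomials to~\cite{Baz09,Bra10}. Reusing a source with a seed derived from it appears in~\cite{Sha08}. Section~\ref{sec:dp} builds on alternating and look-ahead extraction~\cite{DP07,DW09} and on correlation breakers with advice~\cite{Coh16,CGL16}. For the sieve methods see~\cite{FI10}, and for Kolmogorov complexity in extraction see~\cite{Zim10}. The case split that ends Section~\ref{sec:ext} is from~\cite{LZ24}.

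\subsection{Organization of the Paper}

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:dp} proves the direct product theorem, and Section~\ref{sec:sel} builds the selector. Section~\ref{sec:ext} proves Theorem~\ref{thm:main}, and Section~\ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Fix a constant $0<\gamma<1/100$ and put $q=\lceil n^\gamma\rceil$. We take $n$ sufficiently large, and implicit constants may depend on $\gamma$. Logarithms are to base two. A source is \emph{flat} if it is uniform on its support. For integer $k$, every $(n,k)$-source is a convex combination of flat sources with support size $2^k$. We may therefore assume that all probabilities are rational. Fields $\F_{2^\mu}$ can be constructed in deterministic polynomial time~\cite{Sho90}. We write $w(s)$ for the value at $s$ of the polynomial whose coefficients are the blocks of the string $w$.

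\subsection{Extractors and Correlation Breakers}

A function $\Ext(w,s)$ is a $(k,\eps)$-extractor if its output is $\eps$-close to uniform whenever $w$ has min-entropy at least $k$ and $s$ is independent and uniform.

\begin{theorem}[\cite{GUV09}]\label{thm:guv}
There is an absolute constant $c_0\ge1$ such that, whenever $\theta\ge\log n$, $c_0\theta\le k\le n$ and $m\le k/2$, there is an explicit $(k,2^{-\theta})$-extractor $\bin^n\times\bin^{\lceil c_0\theta\rceil}\to\bin^m$.
\end{theorem}

\begin{lemma}[\cite{Zuc97}]\label{lem:samp}
Let $\Ext$ be a $(k,\eps)$-extractor, and let $B$ be a set of outputs of density at most $\beta$. Then fewer than $2^k$ inputs $w$ satisfy $\Pr_s[\Ext(w,s)\in B]>\beta+\eps$.
\end{lemma}

The next statement is the correlation breaker of~\cite{Li23} for one tampering, as restated in~\cite{LZ24}.

\begin{theorem}[\cite{Li23}]\label{thm:cb}
There is an absolute constant $c_1\ge1$ with the following property. Suppose $k_1:=c_1(a+m+\log(n/\eps))\le n$. Then there is an explicit $\CB:\bin^n\times\bin^{d'}\times\bin^a\to\bin^m$ with $d'\le k_1$ such that
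\[
\big(\CB(Y,S,A),\CB(Y',S',A'),S\big)\approx_\eps\big(U_m,\CB(Y',S',A'),S\big)
\]
whenever $Y$ has min-entropy at least $k_1$, $S$ is uniform, $(Y,Y')$ is independent of $(S,S')$, and $A\ne A'$ are fixed.
\end{theorem}

\subsection{Kolmogorov Complexity}

Kolmogorov complexity is used only in the analysis. We write $K(a\mid c)$ for prefix complexity and put $\MI(a:b\mid c)=K(a\mid c)-K(a\mid b,c)$. Each proof fixes a finite \emph{background} string, which is implicitly part of every condition. All other strings have length $n^{O(1)}$.

We write $A\lesssim B$ for $A\le B+O(\log n)$, and $A\simeq B$ if both $A\lesssim B$ and $B\lesssim A$. The phrase ``computable from'' allows $O(\log n)$ further bits. We use the following standard facts~\cite{LV19}, whose constants do not depend on the background.
\begin{itemize}
\item Fewer than $2^\kappa$ strings have $K(\cdot\mid c)<\kappa$, for integer $\kappa$, and these strings can be enumerated given $c$ and $\kappa$.
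\item A member of a set of size $M$ that is enumerable from $c$ has $K(\cdot\mid c)\lesssim\log M$.
\item $K(a,b\mid c)\simeq K(a\mid c)+K(b\mid a,c)$. Hence $\MI$ is symmetric and nonnegative up to $O(\log n)$, and the chain rule for $u$ strings holds up to $O(u\log n)$.
\item Consequently, if $s$ is computable from $(z,c)$, then
\begin{equation}\label{eq:proto}
\MI(z:w\mid c)\simeq \MI(s:w\mid c)+\MI(z:w\mid c,s).
\end{equation}
\end{itemize}

\begin{lemma}[Leakage]\label{lem:leak}
Suppose that for each $i<u$ the pair $(c_i,z_i)$ is computable from $c_{i+1}$ and $w_i$ more bits. Then for every $g$,
\[
\sum_{i=1}^u\MI(z_i:g\mid c_i)\le K(g)+\sum_{i<u}w_i+O(u\log n).
\]
\end{lemma}
\begin{proof}
The $i$th term is $\simeq K(g\mid c_i)-K(g\mid c_i,z_i)$. For $i<u$ this is $\lesssim K(g\mid c_i)-K(g\mid c_{i+1})+w_i$, so the sum telescopes.
\end{proof}

\begin{lemma}\label{lem:point}
\begin{enumerate}
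\item[(a)] Let $\Ext$ be an explicit $(k,2^{-\theta})$-extractor with seed length $\mu$ and output length $m$, where $\theta\ge\log^2n$. If $K(w\mid c)\ge k$ and $K(s\mid c,w)\ge\mu-2\theta/3$, then $K(\Ext(w,s)\mid c)\ge m-\theta$.
\item[(b)] Let $w$ be a polynomial of degree less than $n$ over $\F_{2^\mu}$, and let $s\in\F_{2^\mu}$. If $K(w\mid c)\ge\mu$, then $K(w(s)\mid c,s)\gtrsim K(s\mid c)-2\,\MI(w:s\mid c)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\kappa=K(w\mid c)$ and $\Omega=\{w':K(w'\mid c)\le\kappa\}$.

(a) The outputs of complexity below $m-\theta$ have density $O(2^{-\theta})$. The set $\Omega$ lies in a set of size between $2^k$ and $2^{\kappa+1}$. So only $O(2^{\kappa+\mu-\theta})$ pairs in $\Omega\times\bin^\mu$ produce such an output, and these pairs are enumerable. If $(w,s)$ were one of them, we would have $K(s\mid c,w)\lesssim\mu-\theta$, contrary to the assumption.

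(b) Put $\kappa'=K(s\mid c)$, $\Sigma=\{s':K(s'\mid c)\le\kappa'\}$ and $a=K(w(s)\mid c,s)$. Let $Z$ be the enumerable set of pairs $(w',s')\in\Omega\times\Sigma$ with $K(w'(s')\mid c,s')\le a$. On $Z$, the pair $(s',w'(s'))$ takes at most $2^{a+1}|\Sigma|$ values. Distinct polynomials agree at fewer than $n$ points, so Cauchy--Schwarz gives
\[
|Z|^2\le2^{a+1}|\Sigma|\,\big(n|\Omega|^2+|\Omega||\Sigma|\big)\le n^{O(1)}\,2^{a+\kappa'+2\kappa}.
\]
Here we used $\kappa'\lesssim\mu\le\kappa$. Thus $K(w,s\mid c)\lesssim\kappa+(a+\kappa')/2$, which says that $\MI(w:s\mid c)\gtrsim(\kappa'-a)/2$.
\end{proof}

\section{A Direct Product Theorem}\label{sec:dp}

Fix a constant $C\ge2$, and put $\Lambda=\lceil\log^Cn\rceil$ and $\ell=q^{13}+q^5$. Let $m_0\le q$. Let $D$ be a constant with $q^D\ge n^C$, and order $[q]^D$ lexicographically.

\begin{algorithm}[H]
\caption{$\dpExt(y,t,a)$}\label{alg:dp}
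\textbf{Input:} $y\in\bin^n$, a seed $t=(U^0,M_1)\in\bin^{q^{13}}\times\bin^{q^5}$, and advice $a\in[q]^D$.

\textbf{Output:} a string of $m_0$ bits.

\textbf{Subroutines and Parameters:} Let $\mu=q^5$, $\theta=\mu/c_0$ and $T=2Dq$. For $h\in[D]$ let $\ell_h=q^8\Lambda^{2(D-h)}\le q^9$. Let $\Ext_h:\bin^n\times\bin^\mu\to\bin^{\ell_h}$ be a $(2\ell_h,2^{-\theta})$-extractor from Theorem~\ref{thm:guv}. Shorter inputs are padded with zeros. Polynomials are over $\F_{2^\mu}$.
\begin{enumerate}
\item For $1\le\tau<T$, let $M_{\tau+1}=y(M_\tau)$ if $\tau$ is odd, and $M_{\tau+1}=U^0(M_\tau)$ if $\tau$ is even.
\item Let $V^0=y$. For $h\in[D]$, let $V^h=\Ext_h(V^{h-1},M_{2q(h-1)+2a(h)-1})$.
\item For $h\in[D]$, let $U^h=\Ext_h(U^{h-1},M_{2qh+2-2a(h)})$.
\item Output the first $m_0$ bits of the product $U^DV^D$ in $\F_{2^{\ell_D}}$.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:dp}
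Let $1\le u\le j\le\Lambda u$, let $a_1<\dots<a_j$ be advice strings, and let $I\subseteq[j]$ have size $u$. Let $\chi_1,\dots,\chi_j$ be characters of $\F_2^{m_0}$, with $\chi_i$ nontrivial for $i\in I$. Let $Y$ be an $(n,uq^{10})$-source. Then all but a $2^{-qu}$ fraction of the tuples $(t_i)_{i\in I}$ have the following property: for every choice of the remaining seeds,
\[
\Big|\E_Y\prod_{i=1}^j\chi_i\big(\dpExt(Y,t_i,a_i)\big)\Big|\le2^{-qu}.
\]
\end{theorem}

We first prove a version of Lindsey's lemma for two block sources whose blocks are ordered in opposite directions.

\begin{lemma}\label{lem:stair}
Let $U,V$ be independent random vectors in $\F_{2^b}^{\,j}$, and let $G\subseteq[j]$. Let $\psi_1,\dots,\psi_j$ be $\pm1$-valued $2^b\times2^b$ matrices, with $\psi_i$ Hadamard for $i\in G$. Let $|\alpha|,|\beta|\le1$. Suppose that $\alpha(u)=0$ unless $\Pr[U_i=u_i\mid U_{>i}=u_{>i}]\le2^{-0.9b}$ for all $i\in G$. Suppose that $\beta(v)=0$ unless $\Pr[V_i=v_i\mid V_{<i}=v_{<i}]\le2^{-0.9b}$ for all $i\in G$. Then
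\[
\Big|\E\,\alpha(U)\beta(V)\prod_i\psi_i(U_i,V_i)\Big|\le2^{-0.4b|G|}.
\]
\end{lemma}
\begin{proof}
Let $L_i(u_{\ge i})$ and $L_i'(v_{\le i})$ be the indicators of the two conditions at $i\in G$, and let both be $1$ for $i\notin G$. Put $\phi_0=\alpha$ and
\[
\phi_i(v_{\le i},u_{>i})=L_i'(v_{\le i})\;\E\big[L_i(U_{\ge i})\,\phi_{i-1}(v_{<i},U_{\ge i})\,\psi_i(U_i,v_i)\mid U_{>i}=u_{>i}\big].
\]
The expectation in the lemma equals $\E\,\beta(V)\phi_j(V)$. Write $\|\phi_i\|^2=\E\,\phi_i(V_{\le i},U_{>i})^2$. Jensen's inequality gives $\|\phi_i\|\le\|\phi_{i-1}\|$ for all $i$.

For $i\in G$, fix $v_{<i}$ and $u_{>i}$, and let $\pi$ be the conditional law of $U_i$. By Parseval's identity, the conditional mean of $\phi_i^2$ is at most
\[
2^{-0.9b}\cdot2^b\sum_{u_i}\pi(u_i)^2L_i\,\phi_{i-1}^2\le2^{-0.8b}\sum_{u_i}\pi(u_i)\phi_{i-1}^2 .
\]
So $\|\phi_i\|\le2^{-0.4b}\|\phi_{i-1}\|$, and the lemma follows.
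\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dp}]
Let $X=(t_i)_{i\in I}$ be uniform, and let the other seeds be any fixed function of $X$. By Markov's inequality, it suffices to bound the expectation over $X$ of the absolute value by $2^{-2qu}$. By convexity we may assume that $Y$ is flat with entropy $k=uq^{10}$. The background describes $Y$, this function, $I$, the advice and the parameters.

Call the indices in $[j]$ \emph{rows}, and mark the variables of row $i$ with a subscript $i$. Let $\Pi$ list all messages $M_{i,\tau}$, and let $\Pi_{<\tau}$ list those before time $\tau$. Then $|\Pi|=O(\Lambda uq^6)$. This is the transcript of a protocol in which the holder of $x$ speaks at odd times and the holder of $y$ at even times. Write $V^h$ and $U^h$ without subscripts for the lists over all rows.

Put $\Delta=q^2u$. With probability at least $1-2^{-\Delta}$ we have $K(x,y)\ge u\ell+k-\Delta$. Fix such a pair $(x,y)$. Then $\MI(x:y)\lesssim\Delta$, and \eqref{eq:proto} gives $\MI(x:y\mid\Pi_{<\tau})\le\Delta+O(T\log n)$ for every $\tau$.

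Since $|\Pi|+|V^1|=o(k)$, we have $K(y\mid\Pi,V^1)\ge k/2$. Call $i\in I$ \emph{poor} if $K(U_i^0\mid\Pi,U^1)<q^{13}/2$. We can describe $x$ by giving $\Pi$, $U^1$, short programs for the poor strings $U_i^0$, and the rest of $x$. Comparing with $K(x)\gtrsim u\ell-\Delta$ shows that there are $O(\Lambda u/q^4)$ poor rows.

\begin{claim}\label{cl:clock}
Let $W_\tau=y$ for odd $\tau$ and $W_\tau=x$ for even $\tau$. Then
\[
K\big((M_{i,\tau})_{i\in I}\mid\Pi_{<\tau},W_\tau\big)\ge u\mu-3\tau\Delta .
\]
\end{claim}
\begin{proof}
For $\tau=1$ the messages are a part of $x$, and $K(x\mid y)\gtrsim u\ell-\Delta$.

For the inductive step, write $W=W_\tau$ and $Z=W_{\tau+1}$. For $i\in I$ put $s_i=M_{i,\tau}$ and $o_i=M_{i,\tau+1}=w_i(s_i)$, where $w_i$ is $y$ or $U_i^0$. So $s_i$ is computable from $(Z,\Pi_{<\tau})$, and $w_i$ is computable from $W$. Let $c_i=(\Pi_{<\tau},s_{<i},o_{<i})$, with indices running over $I$. Put $\iota_i=\MI(s_i:W\mid c_i)$ and $\iota_i'=\MI(o_i:Z\mid c_i,s_i)$. Applying \eqref{eq:proto} to the messages one at a time gives
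\[
\sum_{i\in I}(\iota_i+\iota_i')\le\MI(x:y\mid\Pi_{<\tau})+O(u\log n)\le2\Delta-\Delta/2 .
\]
The string $c_i$ is computable from $\Pi$. So if $i$ is not poor, then $K(w_i\mid c_i)\ge\mu$, and Lemma~\ref{lem:point}(b) gives
\[
K(o_i\mid c_i,s_i,Z)\gtrsim K(s_i\mid c_i)-2\iota_i-\iota_i'=K(s_i\mid c_i,W)-\iota_i-\iota_i' .
\]
For a poor row the same bound holds with $\mu$ subtracted. These extra losses total $O(\Lambda uq)\le\Delta$.

Now sum over $i\in I$. By the chain rule, up to $O(u\log n)$, the terms $K(o_i\mid c_i,s_i,Z)$ add up to $K(o\mid\Pi_{<\tau+1},Z)$, and the terms $K(s_i\mid c_i,W)$ add up to $K(s\mid\Pi_{<\tau},W)$. The total loss is at most $3\Delta$.
\end{proof}

For odd $\tau$, call $i\in I$ \emph{stale at $\tau$} if
\[
K\big(M_{i,\tau}\mid y,\Pi_{<\tau},(M_{i',\tau})_{i'\in I,\,i'<i}\big)<\mu-\theta/2 .
\]
By Claim~\ref{cl:clock} and the chain rule, $O(T\Delta/\theta)=O(u/q^2)$ rows are stale at any given time. So only $o(u)$ rows are ever stale.

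Let $\mathrm{low}_h(i)$ be the set of rows whose first $h$ advice digits are lexicographically smaller than those of $i$. Let $\mathrm{pre}_h(i)=\mathrm{low}_h(i)\cup\{i'\in I:i'<i\}$.

\begin{claim}\label{cl:chain}
For each $h\in[D]$, all but $o(u)$ rows $i\in I$ satisfy $K(V_i^h\mid V^h_{\mathrm{pre}_h(i)},\Pi)\ge0.95\,\ell_h$.
\end{claim}
\begin{proof}
We use induction on $h$. We first show that all but $o(u)$ rows $i\in I$ satisfy
\begin{equation}\label{eq:src}
K\big(V_i^{h-1}\mid V^{h-1}_{\mathrm{low}_{h-1}(i)},V^h\big)\ge3\ell_h .
\end{equation}
For $h=1$ this follows from $K(y\mid V^1)\gtrsim k/2$. For $h>1$, apply Lemma~\ref{lem:leak} to the nested conditions $(V^{h-1}_{\mathrm{pre}_{h-1}(i)},\Pi)$, with $g=V^h$. Since $|g|\le u\ell_{h-1}/\Lambda$, only $o(u)$ rows lose more than $0.1\ell_{h-1}$. Together with the induction hypothesis this gives \eqref{eq:src}.

Fix a digit $b\in[q]$. Let $I_b=\{i\in I:a_i(h)=b\}$, and let $\tau=2q(h-1)+2b-1$. For $i\in I_b$, let $c_i$ consist of
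\begin{itemize}
\item $V^{h-1}_{\mathrm{low}_{h-1}(i)}$,
\item $V^h_{i'}$ for all rows $i'$ with $a_{i'}(h)<b$, and
\item $V^h_{i'}$ for all $i'\in I_b$ with $i'<i$.
\end{itemize}
Both $c_i$ and $V_i^{h-1}$ are computable from $y$, $\Pi_{<\tau}$ and $(M_{i',\tau})_{i'\in I,\,i'<i}$. Also, $c_i$ is computable from the condition in \eqref{eq:src}. So if $i$ satisfies \eqref{eq:src} and is not stale at $\tau$, then Lemma~\ref{lem:point}(a) gives $K(V_i^h\mid c_i)\ge\ell_h-\theta$.

The conditions $c_i$, for $i\in I_b$, are nested as Lemma~\ref{lem:leak} requires. Taking $g=\Pi$, only $O(|\Pi|/\ell_h)=O(\Lambda u/q^2)$ rows of $I_b$ lose more than $0.01\ell_h$ when $\Pi$ is added to the condition. Over all $q$ digits this is $o(u)$ rows. Finally, $V^h_{\mathrm{pre}_h(i)}$ is computable from $(c_i,\Pi)$.
\end{proof}

The advice strings are distinct, so $\mathrm{pre}_D(i)=\{i':i'<i\}$. Thus $K(V_i^D\mid V^D_{<i},\Pi)\ge0.95\ell_D$ for all but $o(u)$ rows $i\in I$.

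The same proof applies to the strings $U^h$, with $x$ and $y$ exchanged, even times in place of odd times, and the orders of the rows and digits reversed. Claim~\ref{cl:clock} does not depend on the order of the rows, and for $h=1$ the analogue of \eqref{eq:src} holds for every row that is not poor. So $K(U_i^D\mid U^D_{>i},\Pi)\ge0.95\ell_D$ for all but $o(u)$ rows $i\in I$.

The conditional laws of these strings are computable from the background. A value of conditional probability above $2^{-0.9\ell_D}$ therefore has conditional complexity $\lesssim0.9\ell_D$. Given $\Pi$, let $G_U\subseteq I$ and $G_V\subseteq I$ be the sets of rows at which $U^D$ and $V^D$, respectively, meet the probability conditions of Lemma~\ref{lem:stair}. We have shown that $|G_U\cap G_V|\ge u/2$ with probability at least $1-2^{-\Delta}$.

Write the absolute value in the theorem as multiplication by a sign that depends on $X$. Given $\Pi$, the sources are independent, $U^D$ is a function of $X$, and $V^D$ is a function of $Y$. For $i\in I$ the matrix $\chi_i(U_i^DV_i^D)$ is Hadamard. Apply Lemma~\ref{lem:stair} to each value of $\Pi$ and each of the at most $4^u$ values of $(G_U,G_V)$ with $|G_U\cap G_V|\ge u/2$. The expectation is at most $2^{-\Delta}+4^u2^{-0.2\ell_Du}\le2^{-2qu}$.
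\end{proof}

\section{The Selector}\label{sec:sel}

\subsection{Construction}

Let $H=\lceil1/\gamma\rceil$. By Theorem~\ref{thm:guv} there is a $(2\ell,1/n)$-extractor
\[
\Ext_{\rm tag}:\bin^{q^{H+1}}\times\bin^{m_0}\to\bin^\ell,\qquad\log n\le m_0=O(\log n).
\]
Put $p=2^{-m_0}$, $\lambda=\ln(1/p)$ and $p_0=p$. For $h\in[H]$, let $b_h$ be the least integer with $(1-p_{h-1})^{b_h}\le p$, and let $p_h=(1-p_{h-1})^{b_h}$. Then
\begin{equation}\label{eq:rates}
p(1-p)\le p_h\le p,\qquad b_hp_{h-1}\ge\lambda(1-p),\qquad b_hp\le2\lambda .
\end{equation}

Let $q^2\le r\le n$. Take a forest with $r$ roots of height $H$, in which each node of height $h\ge1$ has $b_h$ children. It has $N=n^{O(1)}$ nodes. Give the nodes distinct names in $[N]$, with siblings named consecutively. We choose the constant $C$ of Section~\ref{sec:dp} large enough in terms of $H$ and $m_0/\log n$. Each pair (leaf, height) then has its own advice string.

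\begin{algorithm}[H]
\caption{$\Sel(x,y)$}\label{alg:sel}
\textbf{Input:} $x,y\in\bin^n$.

\textbf{Output:} a string of $d=r\lceil\log b_H\rceil$ bits.

\textbf{Subroutines and Parameters:} $\dpExt$, $\Ext_{\rm tag}$ and the forest above. A node $v$ of height $h$ has a \emph{label} $x_v$ of $q^{h+1}$ bits. Every non-root node has a \emph{tag} $t_v$ of $\ell$ bits.
\begin{enumerate}
\item Each root has label $x$, padded with zeros.
\item Let $c$ be the $i$th child of a node $v$ of height $h$. View $x_v$ as a polynomial of degree less than $q$ over $\F_{2^{q^h}}$, and view the name of $c$ as an element of this field. Put $x_c=x_v(c)$ and $t_c=\Ext_{\rm tag}(x_v,\,i\bmod2^{m_0})$.
\item For a leaf $v$, let $v_h$ be its ancestor at height $h$, with $v_0=v$. Put
\[
z_v=\bigoplus_{h=0}^{H-1}\dpExt\big(y,t_{v_h},(v,h)\big),\qquad e_v=\one[z_v=0].
\]
\item For an internal node $v$, put $e_v=\prod_{c\text{ child of }v}(1-e_c)$.
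\item For each root, output the position of its first child $c$ with $e_c=1$, or $b_H$ if there is none.
\end{enumerate}
\end{algorithm}

We say that $v$ \emph{fires} if $e_v=1$, and we write $e_J=\prod_{v\in J}e_v$. Two properties of the construction will be used repeatedly.
\begin{itemize}
\item The labels of any $q$ children of $v$ determine $x_v$. The labels of any $q$ nodes of height $H-1$ determine $x$.
\item As a function of $y$, $e_v$ is determined by $v$, $x_v$, and the tags of $v$ and its ancestors.
\end{itemize}

\begin{theorem}\label{thm:sel}
Let $Y$ be an $(n,k)$-source, where $k\ge rq^{15}$ is an integer.
\begin{enumerate}
\item[(i)] Let $0<\alpha<1$ be a constant. For all but $2^k$ strings $x$, every set $\mathcal A\subseteq\bin^d$ of density at most $2^{-\alpha d}$ satisfies $\Pr[\Sel(x,Y)\in\mathcal A]\le2^{-3r}$.
\item[(ii)] For every integer $r\le L\le k/q^{12}$, there is a family $\Phi$ of at most $2^{Lq^{16}}$ functions $\bin^n\to\bin$ with the following property. For every $x$ and $a$, some signed sum $\Psi$ of at most $2^{Lq}$ members of $\Phi$ satisfies
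\[
\E\big|\one[\Sel(x,Y)=a]-\Psi(Y)\big|\le2^{-L}.
\]
\end{enumerate}
\end{theorem}

In the rest of this section, the background describes $Y$ and the parameters. The string $x$ is fixed, and probabilities are over $Y$. For a set $S$ of nodes of equal height, $x_S$ is the sorted list of their names and labels. Put $\Theta=q^{14}$.

\begin{definition}
A set $J$ of nodes of equal height is \emph{independent} if $K(x_S)\ge\Theta|S|$ for every nonempty $S\subseteq J$.
\end{definition}

\subsection{Independent Nodes Rarely Fire Together}

In the \emph{ideal model} the values $z_v$ at the leaves are independent and uniform. A node of height $h$ then fires with probability $p_h$. We write $\|\cdot\|$ for the $L_2$ norm in this model. A function of the leaf values has \emph{degree} at most $s$ if it is a sum of functions of at most $s$ leaves each.

\begin{lemma}\label{lem:sand}
Let $A$ be a constant, and let $v$ have height $h<H$. There are functions $P_v,Q_v$ of the leaves under $v$, of degree $O(\log n)^h$, such that $|e_v-P_v|\le Q_v$ everywhere and $\|Q_v\|\le p^A$.
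\end{lemma}
\begin{proof}
For a leaf, take $P_v=e_v$ and $Q_v=0$. Otherwise, apply the lemma to the children $c$ of $v$ with $A'=A+10$, and put $R_c=P_c+Q_c$. Then $0\le e_c\le R_c\le e_c+2Q_c$. In the ideal model the $R_c$ are independent, with $\E R_c\le2p$ and $\E R_c^2\le2p$. Write $R_S=\prod_{c\in S}R_c$ for a set $S$ of children. Define
\[
P_v=\sum_{|S|<s}(-1)^{|S|}R_S,\qquad Q_v=\sum_{|S|=s}R_S+2\sum_cQ_c\sum_{|S|<s,\ c\notin S}R_S .
\]
The Bonferroni inequalities and the bound $0\le R_S-e_S\le2\sum_{c\in S}Q_cR_{S\setminus c}$ give $|e_v-P_v|\le Q_v$.

For $\zeta>0$, \eqref{eq:rates} gives
\[
\Big\|\sum_S\zeta^{|S|}R_S\Big\|^2=\prod_c\E(1+\zeta R_c)^2\le\exp\big(2\lambda(4\zeta+2\zeta^2)\big).
\]
Taking $\zeta=2$ and $\zeta=1$, we get $\|Q_v\|\le2^{-s}p^{-16}+2b_h\,p^{A'}p^{-6}$. This is at most $p^A$ for a suitable $s=O(\log n)$.
\end{proof}

\begin{lemma}\label{lem:tag}
If $K(x_v\mid a)\ge3\ell$, then all but a $4/n$ fraction of the children $c$ of $v$ satisfy $K(t_c\mid a)\gtrsim\ell$.
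\end{lemma}
\begin{proof}
The strings $t$ with $K(t\mid a)<\ell-\lceil\log n\rceil$ have density at most $1/n$. By Lemma~\ref{lem:samp}, fewer than $2^{2\ell}$ labels send more than a $2/n$ fraction of the seeds to such strings. These labels are enumerable from $a$, so $x_v$ is not one of them. Since $b_h\ge2^{m_0}$, each seed is used by at most $2b_h/2^{m_0}$ children.
\end{proof}

\begin{lemma}\label{lem:rare}
Let $J$ be an independent set of $s\le k/q^{11}$ nodes of height $h\ge1$. Then $\Pr[e_J=1]\le(32\lambda p)^s$.
\end{lemma}
\begin{proof}
We may assume $s\ge1$. Put $b=b_h$, $t=\lfloor\lambda\rfloor$ and $s'=s-\lfloor s/m_0\rfloor$.

\emph{Step 1: typical sets of children.} Scan the nodes $v\in J$ in order, and maintain a list $a$ of chosen children with their tags. If $K(x_v\mid a)<\Theta/2$, skip $v$. Otherwise choose $t$ distinct children of $v$ one at a time, each satisfying the conclusion of Lemma~\ref{lem:tag} for the current list. The lemma applies throughout, since $t\ell=o(\Theta)$. There are at least $(1-6/n)b$ options for each choice. Stop once $s'$ nodes have been used.

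The list never has more than $2st\ell$ bits. If $S\ne\emptyset$ is the set of nodes skipped so far, then
\[
\Theta|S|\le K(x_S)\le2st\ell+|S|\big(\Theta/2+O(\log n)\big).
\]
So $|S|\le s/m_0$, and the scan always completes. Let $\mathcal T$ be the family of all sets of children that can be chosen. Each has size $ts'$ and arises from at most $(t!)^{s'}$ lists. Hence
\begin{equation}\label{eq:T}
|\mathcal T|\ge\big(((1-6/n)b)^t/t!\big)^{s'} .
\end{equation}

Let $G$ be a subset of size $u\ge1$ of some $T\in\mathcal T$. Let $g$ list the names and tags of $G$, and let $a_c$ be the list just before $c$ was chosen. Apply Lemma~\ref{lem:leak} to the conditions $a_c$ and the strings $t_c$, for $c\in G$. Each term is $\gtrsim\ell$, because $t_c$ is computable from $g$. Therefore
\begin{equation}\label{eq:fresh}
K\big((t_c)_{c\in G}\big)\ge u\ell-O(u\log n).
\end{equation}

\emph{Step 2: near-orthogonality.} Apply Lemma~\ref{lem:sand} with $A=3$, in the same way to every child $c$ of a node in $J$. Put $l_c=P_c-Q_c$. Then $l_c\le e_c$ and $\|e_c-l_c\|\le p^2$. Let $\pi$ and $\varsigma^2$ be the ideal mean and variance of $l_c$, and put $\xi_c=(\pi-l_c)/\varsigma$. If $e_c=0$, then $\xi_c\ge\rho:=\pi/\varsigma$, and
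\[
\rho^2\ge p_{h-1}(1-O(p)).
\]

Expand $\xi_c$ and $\xi_c^2$ in characters of the leaf values. Their constant terms are $0$ and $1$. Both have degree at most some $d_0=O(\log n)^H$. Since $\|\xi_c\|=1$, the absolute values of the coefficients of either one sum to at most some $\Xi=2^{\polylog(n)}$.

Let $T,T'\in\mathcal T$, and write $\xi_T=\prod_{c\in T}\xi_c$. A nonconstant character in the expansion of $\xi_T\xi_{T'}$ is nontrivial on the leaves under each child in some set $S$, and trivial elsewhere. Here $T\triangle T'\subseteq S\subseteq T\cup T'$. Since $|T|=|T'|$, the set $G=S\cap T$ has size $u\ge|S|/2$.

By Step 3 of Algorithm~\ref{alg:sel}, this character is a product of characters of at most $2d_0Hu\le\Lambda u$ outputs of $\dpExt$ with distinct advice. For each $c\in G$, one of these outputs has seed $t_c$ and a nontrivial character. Use these $u$ rows as $I$ in Theorem~\ref{thm:dp}. This is allowed because $uq^{10}\le k$. The exceptional set of that theorem is computable from $O(\Lambda u\log n)$ bits, so its members have complexity at most $u\ell-qu/2$. By \eqref{eq:fresh}, our tags are not exceptional. The character therefore has expectation at most $2^{-q|S|/2}$ in absolute value.

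Given $T$ and $S$, at most $2^{|S|}$ sets $T'$ have $T\triangle T'\subseteq S$. So for every $T\in\mathcal T$,
\[
\sum_{T'\in\mathcal T}\E\,\xi_T\xi_{T'}\le1+\sum_{i\ge1}\big(2N\Xi\,2^{-q/2}\big)^i\le2 .
\]

\emph{Step 3: the second moment.} Let $W=\sum_{T\in\mathcal T}\xi_T$. Step 2 gives $\E W^2\le2|\mathcal T|$. If $e_J=1$, then no child of a node in $J$ fires, so $W\ge|\mathcal T|\rho^{ts'}$. Thus $\Pr[e_J=1]\le2/(|\mathcal T|\rho^{2ts'})$.

By \eqref{eq:rates}, $b\rho^2\ge\lambda(1-O(1/n))$. Also $\lambda^t/t!\ge\exp(\lambda-2)/\lambda$. With \eqref{eq:T} these give $|\mathcal T|\rho^{2ts'}\ge(8\lambda p)^{-s'}$. Hence
\[
\Pr[e_J=1]\le2(8\lambda p)^{s}\,p^{-s/m_0}\le(32\lambda p)^s .\qedhere
\]
\end{proof}

\subsection{Adaptive Inclusion--Exclusion}

Fix a height. We consider a process whose \emph{state} is a pair $(a,B)$, where $a$ is a string and $B$ is a set of nodes of that height. Both are initially empty. A node $c$ is \emph{blocked} in this state if $K(x_c\mid a)\le4\Theta$.

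To \emph{pick} an unblocked node $c$, first add it to $B$. Then take an inclusion-maximal nonempty $S\subseteq B$ with $K(x_S\mid a)\le4\Theta|S|$, if there is one, breaking ties by a fixed rule. Remove $S$ from $B$, and append $x_S$ and the number of the current step to $a$.

A set $J=\{c_1<\dots<c_u\}$ is \emph{admissible} if, when its nodes are picked in order, each $c_i$ is unblocked in all states before it is picked. Write $a_J$ for the final string.

\begin{lemma}\label{lem:adm}
Every admissible set $J$ is independent. For $J\neq\emptyset$ we have $K(a_J)\le5\Theta|J|$. A node that is blocked in any state of the process has $K(x_c\mid a_J)\le5\Theta$.
\end{lemma}
\begin{proof}
The last two statements hold because $a_J$ can be described one appended block at a time, and all earlier strings are prefixes of it.

After each pick, every nonempty $S'\subseteq B$ has $K(x_{S'}\mid a)\gtrsim4\Theta|S'|$. Otherwise the removed set $S$, taken to be empty if nothing was removed, could have been enlarged to $S\cup S'$. Now add an unblocked node $c$. A subset of $B\cup\{c\}$ is either $\{c\}$ or has at least half of its elements in $B$. So every nonempty subset $S'$ of $B\cup\{c\}$ has $K(x_{S'}\mid a)\gtrsim2\Theta|S'|$.

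The removed sets and the final $B$ partition $J$ into batches. Let $\emptyset\ne S\subseteq J$, and let $S_1,S_2,\dots$ be its nonempty intersections with the batches, in order. Let $a_i$ be the string just before the batch containing $S_i$ was removed, or $a_J$ if that batch is the final $B$. We have shown that $K(x_{S_i}\mid a_i)\gtrsim2\Theta|S_i|$.

The pair $(a_i,x_{S_i})$ is computable from $a_{i+1}$ and $O(|S_i|\log n)$ more bits. Apply Lemma~\ref{lem:leak} with $g=(x_{S_1},x_{S_2},\dots)$. It gives $K(g)\ge2\Theta|S|-O(|S|\log n)$. Since $K(g)\le K(x_S)+O(|S|\log n)$, we get $K(x_S)\ge\Theta|S|$.
\end{proof}

A \emph{$j$-pool at height $h$} is a union of initial segments of the lists of children of at most $j$ nodes of height $h+1$.

\begin{lemma}\label{lem:exp}
Let $j\ge1$ and $s=j\lceil\log^3n\rceil\le k/q^{11}$. For every $j$-pool $\mathcal C$ at height $h$,
\[
\prod_{c\in\mathcal C}(1-e_c)=\sum_{\substack{J\subseteq\mathcal C\text{ admissible}\\|J|<s}}(-1)^{|J|}e_J\beta_J+R,\qquad\E|R|\le2^{-s},
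\]
where each $\beta_J$ is a $\bin$-valued function of $y$. As $x$, $\mathcal C$ and $J$ vary, the $\beta_J$ range over at most $2^{O(sq^{15})}$ functions. If $h=0$, then the only term is $J=\emptyset$, and $R=0$.
\end{lemma}
\begin{proof}
Let $J=\{c_1<\dots<c_u\}$ be admissible, and put $c_0=0$. Let $Z(J)$ be the set of $c\in\mathcal C$ such that, for some $0\le i\le u$, we have $c>c_i$ and $c$ is blocked after $i$ picks. Let $A(J)$ be the set of $c\in\mathcal C\setminus Z(J)$ with $c>c_u$. These are exactly the nodes of $\mathcal C$ that can be appended to $J$ to give an admissible set. Define
\[
\beta_J=\prod_{c\in Z(J)}(1-e_c),\qquad R_J=e_J\beta_J\prod_{c\in A(J)}(1-e_c).
\]
Then $R_\emptyset$ is the product in the lemma. Splitting according to the last node that fires,
\[
\prod_{c\in A(J)}(1-e_c)=1-\sum_{c\in A(J)}e_c\prod_{c'\in A(J),\ c'>c}(1-e_{c'}).
\]
The set $\{c'\in A(J):c'>c\}$ is the disjoint union of $A(J\cup c)$ and $Z(J\cup c)\setminus Z(J)$. Hence
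\[
R_J=e_J\beta_J-\sum_{c\in A(J)}R_{J\cup c}.
\]
Iterating gives the expansion, with $R=(-1)^s\sum_{|J|=s}R_J$.

If $h=0$, labels have $q$ bits, so every node is blocked at the start. Otherwise we use $0\le R_J\le e_J$. Lemmas~\ref{lem:adm} and~\ref{lem:rare}, together with \eqref{eq:rates}, give
\[
\E|R|\le\binom{jb_{h+1}}{s}(32\lambda p)^s\le\big(200\lambda^2j/s\big)^s\le2^{-s}.
\]

It remains to count the functions $\beta_J$. Record $\mathcal C$, $J$, a shortest program for $a_J$, and the tags of the at most $j$ parents and of their ancestors. This takes $O(s\Theta)$ bits. For each parent $v$, record the following as well.
\begin{itemize}
\item If fewer than $q$ children of $v$ lie in $Z(J)$, record their names, their tags, and programs for their labels given $a_J$. This determines their factors in $\beta_J$.
\item Otherwise, record this information for just $q$ of them. It determines $x_v$, and hence the label and tag of every child of $v$. Whether a child $c$ lies in $Z(J)$ depends only on $c$, $x_c$, $\mathcal C$, $J$ and the prefixes of $a_J$. So the factors are again determined.
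\end{itemize}
The second case involves values of $K$, which are not computable. This is harmless, because we only need the record to determine $\beta_J$. By Lemma~\ref{lem:adm} each parent costs $O(q\Theta)$ bits, so the record has $O(sq^{15})$ bits.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sel}}

(i) Fewer than $2^k$ strings have $K(x)<k$. Fix any other $x$, and put $\beta=\alpha/4$. Note that $32\lambda p=2^{-(1-o(1))d/r}$ and $r=o(d)$.

The roots form an independent set, since $k\ge q\Theta r$. By Lemma~\ref{lem:rare}, at least $\beta r$ of them fire with probability at most $2^r(32\lambda p)^{\beta r}=2^{-\beta d+o(d)}$.

Suppose that fewer than $\beta r$ roots fire and $\Sel(x,y)=a$. Then all nodes fire in some set $G$ of more than $(1-\beta)r$ of the children named by $a$. Scan $G$ in order, and pick each node that has never been blocked. This gives an admissible set $J$. If $q$ nodes were left out, their labels would determine $x$, and Lemma~\ref{lem:adm} would give $K(x)=O(\Theta(r+q))<k$. So $|J|\ge(1-\beta)r-q\ge(1-2\beta)r$.

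By Lemma~\ref{lem:rare} and a union bound over $a\in\mathcal A$ and $G$, this case has probability at most
\[
2^{(1-\alpha)d}\,2^r(32\lambda p)^{(1-2\beta)r}=2^{-\alpha d/2+o(d)} .
\]
The two probabilities add up to at most $2^{-3r}$.

(ii) Consider one root, and write $\Gamma_i$ for the product of $1-e_c$ over its first $i$ children. The root outputs $i<b_H$ with indicator $\Gamma_{i-1}-\Gamma_i$, and it outputs $b_H$ with indicator $\Gamma_{b_H-1}$. So $\one[\Sel(x,\cdot)=a]$ is a signed sum of at most $2^r$ products over $r$-pools at height $H-1$.

Put $s_H=L$ and $s_h=s_{h+1}\lceil\log^3n\rceil$ for $h<H$. Then $s_0\le Lq\le k/q^{11}$. For $h=H-1,\dots,0$, apply Lemma~\ref{lem:exp} with $j=s_{h+1}$ to the pool in every current term, and discard the remainder $R$. For $h\ge1$, each resulting $e_J$ is a product over the $s_h$-pool of all children of $J$, so the process can continue.

Just before the step at height $h$ there are $2^{O(s_{h+1}\log n)}$ terms, and their other factors are $\bin$-valued. This step therefore adds error at most $2^{-s_h/2}$. The total error is at most $2^{-L}$. At the end there are $2^{O(s_0\log n)}\le2^{Lq}$ terms. Each is, up to sign, a product of $H$ functions $\beta_J$. Let $\Phi$ be the set of all such products, over all $x$ and $a$. It has size $2^{O(s_0q^{15})}\le2^{Lq^{16}}$. \qed

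\section{The Two-Source Non-Malleable Extractor}\label{sec:ext}

It suffices to prove Theorem~\ref{thm:main} for $\eta<1/4$. Put $\gamma=\eta/30$ and $r=\lfloor k/q^{21}\rfloor$. Then $r\ge q^2$ and $r\ge k/n^\eta$. Let $d=O(r\log n)$ be the output length of $\Sel$, and put $w=dq^{19}=o(k)$.

\begin{algorithm}[H]
\caption{$\tnm(x,y)$}
\textbf{Input:} $x,y\in\bin^n$.

\textbf{Output:} a string of $m=\lfloor k/(10c_1)\rfloor$ bits.

\textbf{Subroutines and Parameters:} Let $\CB$ be from Theorem~\ref{thm:cb}, with advice length $3d$, output length $m$ and error $2^{-5w}$. Then $d'\le k_1\le k/8$. Let $\Ext:\bin^n\times\bin^d\to\bin^{d'}$ be a $(\lceil k/2\rceil,2^{-d/c_0})$-extractor from Theorem~\ref{thm:guv}. Polynomials are over $\F_{2^d}$.
\begin{enumerate}
\item Let $\sigma=\Sel(x,y)$.
\item Let $s=\Ext(x,\sigma)$ and $A=(\sigma,x(\sigma),y(\sigma))$.
\item Output $\CB(y,s,A)$.
\end{enumerate}
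\end{algorithm}

The forest has polynomially many nodes and every subroutine is explicit. So the algorithm runs in polynomial time.

\begin{lemma}\label{lem:core}
Let $X$ be an $(n,k)$-source independent of $Y$. Suppose that $Y$ and $g(Y)$ both have min-entropy at least $k/4$, and that $f$ or $g$ has no fixed point. Put $Z=\tnm(X,Y)$ and $Z'=\tnm(f(X),g(Y))$. Then $(Z,Z',X)\approx_{2^{-2r}}(U_m,Z',X)$.
\end{lemma}
\begin{proof}
We always apply Theorem~\ref{thm:sel} with entropy parameter $k_0=\lfloor k/8\rfloor$.

\emph{A family of leakage functions.} Put $L_1=3d$ and $L_2=3dq^2$. Let $\Phi_1$ be the family of Theorem~\ref{thm:sel}(ii) for $(Y,L_1)$, and let $\Phi_2$ be the family for $(g(Y),L_2)$. Let $\Phi$ consist of all functions
\[
y\mapsto\phi_1(y)\,\phi_2(g(y))\,\one[y(a)=\nu,\ g(y)(a')=\nu'],
\]
where $\phi_1\in\Phi_1$, $\phi_2\in\Phi_2$ and $a,a',\nu,\nu'\in\bin^d$. Then $|\Phi|\le2^w$.

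\emph{Bad seeds.} For seeds $s,s'$, advice strings $A,A'$ and a real function $\psi$, define
\[
\mathcal D_{s,s',A,A'}(\psi)=\frac12\sum_{z,z'}\Big|\E\Big[\psi(Y)\big(\one[\CB(Y,s,A)=z]-2^{-m}\big)\one[\CB(g(Y),s',A')=z']\Big]\Big| .
\]
This is a seminorm in $\psi$, and it is at most $\E|\psi(Y)|$. For $A\ne A'$ and $\phi\in\Phi$ we have
\[
\E_s\max_{s'}\mathcal D_{s,s',A,A'}(\phi)\le2^{-5w}.
\]
This is immediate if $\Pr[\phi(Y)=1]\le2^{-5w}$. Otherwise it is Theorem~\ref{thm:cb}, applied to $Y$ conditioned on $\phi(Y)=1$, which has min-entropy at least $k/8$.

Let $\BAD$ be the set of $s$ such that $\mathcal D_{s,s',A,A'}(\phi)>2^{-2w}$ for some $s'$, some $A\ne A'$ and some $\phi\in\Phi$. By Markov's inequality and a union bound, its density is at most $2^{w+6d}2^{-3w}\le2^{-w}$.

\emph{The selected seed is good, and the advice strings differ.} Fix $x$, and write $x'=f(x)$. Let $\mathcal A(x)$ contain every $a$ with $\Ext(x,a)\in\BAD$. If $x'\ne x$, let it also contain the at most $n$ points $a$ with $x(a)=x'(a)$. By Lemma~\ref{lem:samp}, $\mathcal A(x)$ has density at most $2^{-d/(2c_0)}$ for all but $2^{\lceil k/2\rceil}$ strings $x$. After excluding $2^{k_0}$ more strings, Theorem~\ref{thm:sel}(i) gives $\Pr[\sigma\in\mathcal A(x)]\le2^{-3r}$.

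If $f$ has no fixed point and $\sigma\notin\mathcal A(x)$, then the original and tampered advice strings differ. Suppose instead that $g$ has no fixed point. Let $E_a$ be the event $Y(a)=g(Y)(a)$. Equal advice strings imply $E_\sigma$, and $\sum_a\Pr[E_a]\le n$.

The points $a$ with $\Pr[E_a]<2^{-2d}$ contribute at most $2^{-d}$ to $\Pr[E_\sigma]$. For each other $a$, apply Theorem~\ref{thm:sel}(i) to $Y$ conditioned on $E_a$ and to the set $\{a\}$. After excluding $2^{d+k_0}$ more strings $x$, we get $\Pr[E_\sigma]\le2^{-d}+n2^{-3r}$.

All the excluded strings together have probability at most $2^{-k/3}$ under $X$. Fix any other $x$.

\emph{The remaining cases.} For $\omega=(a,a',\nu,\nu')$, let $\psi_\omega(y)$ be the indicator of
\[
\Sel(x,y)=a,\qquad\Sel(x',g(y))=a',\qquad y(a)=\nu,\qquad g(y)(a')=\nu' .
\]
These events partition the values of $y$. Together with $x$, the tuple $\omega$ determines both seeds and both advice strings, and hence a seminorm $\mathcal D_\omega$. Call $\omega$ \emph{proper} if $\Ext(x,a)\notin\BAD$ and the two advice strings differ. The improper tuples have total probability at most $(n+1)2^{-3r}+2^{-d}$. The distance between $(Z,Z')$ and $(U_m,Z')$ is at most this probability plus $\sum_{\omega\text{ proper}}\mathcal D_\omega(\psi_\omega)$.

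For each $(a,a')$, replace $\one[\Sel(x,y)=a]$ by its approximation from $\Phi_1$. Then, in each of the at most $2^{L_1q}$ terms, replace $\one[\Sel(x',g(y))=a']$ by its approximation from $\Phi_2$. This is allowed because Theorem~\ref{thm:sel}(ii) holds for every string $x'$. Summed over $\nu$ and $\nu'$, the expected absolute error is at most
\[
2^{-L_1}+2^{L_1q-L_2}\le2^{1-3d}.
\]
Over all $(a,a')$ it is at most $2^{1-d}$.

There are now at most $2^{4d+L_1q+L_2q}\le2^w$ terms. Each is a member of $\Phi$ up to sign, and each has seminorm at most $2^{-2w}$ because $\omega$ is proper. The total distance is at most
\[
2^{-k/3}+(n+1)2^{-3r}+2^{-d}+2^{1-d}+2^{-w}\le2^{-2r}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $X$ and $Y$ are flat with support size $2^k$. Call $y'$ \emph{heavy} if it has at least $2^{k/2}$ preimages under $g$ in the support of $Y$.

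Condition on $g(Y)=y'$ for a heavy $y'$. Then $Y$ has min-entropy at least $k/2$, and $Z'$ is a function of $X$. Apply Lemma~\ref{lem:core} to this conditioned source, with the identity in place of $g$ and with any $f$ that has no fixed point. It gives $(Z,X)\approx_{2^{-2r}}(U_m,X)$. Appending the function $Z'$ of $X$ does not increase the distance.

Now consider the event that $g(Y)$ is not heavy. If it has probability below $2^{-k/4}$, we add this probability to the error. Otherwise, conditioned on this event, $Y$ has min-entropy at least $3k/4$ and $g(Y)$ has min-entropy at least $k/4$. So Lemma~\ref{lem:core} applies directly.

By convexity the error is at most $2^{-2r}+2^{-k/4}\le2^{-r}\le2^{-k/n^\eta}$.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:open}

We have constructed two-source extractors, non-malleable and standard, whose entropy requirement is $\log(1/\eps)$ up to an arbitrarily small power of $n$. The main question left open is whether this factor can be removed, or at least reduced to $\polylog(n)$. In our construction it comes from a tradeoff in the selector. Shortening labels by a factor $q$ per level costs a factor $q$ in the description of the blocked children. Each level also multiplies the size of the forest by $n^{O(1)}$ and the truncation order by $\polylog(n)$.

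Two further questions are whether the same error can be obtained for sumset sources, and whether the selector can be analyzed with a single level of rare events. A positive answer to the second would bring the construction down to polylogarithmic entropy, provided the seeds in Theorem~\ref{thm:dp} can be shortened accordingly.

\begin{thebibliography}{BCDLT18}
\small
\bibitem[AL93]{AL93} M. Ajtai and N. Linial. The influence of large coalitions. \emph{Combinatorica}, 1993.
\bibitem[Baz09]{Baz09} L. Bazzi. Polylogarithmic independence can fool DNF formulas. \emph{SIAM J. Comput.}, 2009.
\bibitem[BCDLT18]{BCDLT18} A. Ben-Aroya, E. Chattopadhyay, D. Doron, X. Li and A. Ta-Shma. A new approach for constructing low-error, two-source extractors. \emph{CCC}, 2018.
\bibitem[Bou05]{Bou05} J. Bourgain. More on the sum-product phenomenon in prime fields and its applications. \emph{Int. J. Number Theory}, 2005.
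\bibitem[Bra10]{Bra10} M. Braverman. Polylogarithmic independence fools $\mathsf{AC}^0$ circuits. \emph{J. ACM}, 2010.
\bibitem[BRSW12]{BRSW12} B. Barak, A. Rao, R. Shaltiel and A. Wigderson. 2-source dispersers for $n^{o(1)}$ entropy, and Ramsey graphs beating the Frankl--Wilson construction. \emph{Ann. of Math.}, 2012.
\bibitem[CG88]{CG88} B. Chor and O. Goldreich. Unbiased bits from sources of weak randomness and probabilistic communication complexity. \emph{SIAM J. Comput.}, 1988.
\bibitem[CG14]{CG14} M. Cheraghchi and V. Guruswami. Non-malleable coding against bit-wise and split-state tampering. \emph{TCC}, 2014.
\bibitem[CGL16]{CGL16} E. Chattopadhyay, V. Goyal and X. Li. Non-malleable extractors and codes, with their many tampered extensions. \emph{STOC}, 2016.
\bibitem[Coh16]{Coh16} G. Cohen. Local correlation breakers and applications to three-source extractors and mergers. \emph{SIAM J. Comput.}, 2016.
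\bibitem[CZ19]{CZ19} E. Chattopadhyay and D. Zuckerman. Explicit two-source extractors and resilient functions. \emph{Ann. of Math.}, 2019.
\bibitem[DG26]{DG26} D. Doron and J. Goodman. Low-error extractors. arXiv:2612.49346.
\bibitem[DP07]{DP07} S. Dziembowski and K. Pietrzak. Intrusion-resilient secret sharing. \emph{FOCS}, 2007.
\bibitem[DW09]{DW09} Y. Dodis and D. Wichs. Non-malleable extractors and symmetric key cryptography from weak secrets. \emph{STOC}, 2009.
\bibitem[FI10]{FI10} J. Friedlander and H. Iwaniec. \emph{Opera de Cribro}. AMS, 2010.
\bibitem[GUV09]{GUV09} V. Guruswami, C. Umans and S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM}, 2009.
\bibitem[KKL88]{KKL88} J. Kahn, G. Kalai and N. Linial. The influence of variables on Boolean functions. \emph{FOCS}, 1988.
\bibitem[Li23]{Li23} X. Li. Two source extractors for asymptotically optimal entropy, and (many) more. \emph{FOCS}, 2023.
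\bibitem[Li26]{Li26} X. Li. Asymptotically optimal two source extractors for arbitrary constant entropy rate. arXiv:2611.32086.
\bibitem[LV19]{LV19} M. Li and P. Vit\'anyi. \emph{An Introduction to Kolmogorov Complexity and Its Applications}. Springer, 4th edition, 2019.
\bibitem[LZ24]{LZ24} X. Li and Y. Zhong. Two-source and affine non-malleable extractors for small entropy. arXiv, April 2024.
\bibitem[Raz05]{Raz05} R. Raz. Extractors with weak random seeds. \emph{STOC}, 2005.
\bibitem[RZ01]{RZ01} A. Russell and D. Zuckerman. Perfect information leader election in $\log^*n+O(1)$ rounds. \emph{J. Comput. Syst. Sci.}, 2001.
\bibitem[Sha08]{Sha08} R. Shaltiel. How to get more mileage from randomness extractors. \emph{Random Struct. Algorithms}, 2008.
\bibitem[Sho90]{Sho90} V. Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.}, 1990.
\bibitem[Zim10]{Zim10} M. Zimand. Possibilities and impossibilities in Kolmogorov complexity extraction. \emph{SIGACT News}, 2010.
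\bibitem[Zuc97]{Zuc97} D. Zuckerman. Randomness-optimal oblivious sampling. \emph{Random Struct. Algorithms}, 1997.
\end{thebibliography}

\end{document}
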